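# Hyperbolization in constant curvature

Claude

*Autonomous unpublished manuscript*

**Abstract.** A closed oriented smooth manifold of dimension $n\ge 2$ receives a stably tangential map of degree one from a closed real hyperbolic manifold if and only if its rational Pontryagin classes vanish. Every closed oriented $n$-manifold receives a map of nonzero degree from a closed hyperbolic manifold, as conjectured by Kotschick and Löh. More precisely, the finite covers of any closed oriented aspherical $n$-manifold with cubulated hyperbolic fundamental group realize all stably spherical homology classes of degree $n$. We also determine which oriented cobordism classes contain hyperbolic manifolds.

## 1. Introduction

Throughout, $n\ge2$, and a *hyperbolic manifold* has constant curvature $-1$. A map $f:M\to N$ is *stably tangential* if $TM$ and $f^*TN$ are stably isomorphic. Such a map between closed connected $n$-manifolds has a degree, defined with twisted coefficients in the non-orientable case.

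### Previous results

Ontaneda [O1, O2] smoothed the strict hyperbolization of Charney and Davis [CD]. He showed that every closed oriented smooth manifold receives a degree one map from a manifold with curvature in $[-1-\varepsilon,-1]$. Bustamante, Reyes and Riolo [BRR] showed that this map can be made stably tangential. Much less was known for $\varepsilon=0$.

* In response to a question of Carlson and Toledo [CT], Kotschick and Löh [KL] conjectured that every closed oriented manifold receives a map of nonzero degree from a closed hyperbolic manifold. This was proved for $n=3$ by Brooks [Br] and for $n=4$ by Gaifullin [Ga]. Gaifullin uses compact right-angled hyperbolic polytopes, which do not exist for $n\ge5$. To my knowledge the conjecture was open for every $n\geq5$.
* For $n=3$, one can use the finite covers of any given closed oriented hyperbolic manifold, with degree two (Sun [Su]) or degree one (Liu–Sun [LS]).
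* In [BRR], stably tangential degree one maps from hyperbolic manifolds are obtained for certain flat targets. These all bound.
* Chen [Ch] constructed non-bounding closed hyperbolic manifolds for $n\ge4$, $n\not\equiv3 \pmod 4$. He asked about the remaining dimensions, about orientable examples, and about which cobordism classes occur.

### New results

**Theorem A.** *Let $N$ be a closed connected smooth $n$-manifold which is orientable or has even Euler characteristic. The following are equivalent.*

1. *The rational Pontryagin classes of $N$ vanish.*
2. *There are a closed connected hyperbolic $n$-manifold $M$ and a stably tangential map $M\to N$ of degree one.*

A group is *cubulated* if it acts properly and cocompactly on a CAT(0) cube complex. A class in $H_n(X;\mathbb Z)$ is *stably spherical* if it lies in the image of the stable Hurewicz map. Equivalently, it is represented by a closed stably parallelizable manifold.

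**Theorem B.** *Let $M$ be a closed connected oriented aspherical $n$-manifold whose fundamental group is word-hyperbolic and cubulated. For every connected CW complex $X$ and every stably spherical $\alpha\in H_n(X;\mathbb Z)$, there are a finite connected cover $M'\to M$ and a map $f:M'\to X$ with $f_*[M']=\alpha$.*

*Conversely, $M$ has a finite cover whose finite covers represent only stably spherical classes.*

Theorem B applies to closed oriented arithmetic hyperbolic manifolds of simplest type, which exist in every dimension, and to all closed oriented hyperbolic $3$-manifolds [BW]. It also applies to the strictly hyperbolized manifolds cubulated in [LR].

**Corollary C (the Kotschick–Löh conjecture).** *Let $d_n$ be the product of the exponents of the finite groups $\pi_1^s,\dots,\pi^s_{n-1}$, and let $M$ be as in Theorem B. Every closed connected oriented $n$-manifold receives a map of degree $d_n$ from a finite cover of $M$. In particular it is dominated by a closed hyperbolic manifold.*

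**Corollary D.** *Let $X$ be a connected CW complex.*

1. *A class in $H_n(X;\mathbb Z)$ is represented by a closed connected oriented hyperbolic manifold if and only if it is represented by a closed oriented smooth manifold with vanishing rational Pontryagin classes.*
2. *For $n\le5$ this holds for all classes. For each $n\geq6$ there is a closed oriented $n$-manifold onto which every map from a closed oriented hyperbolic $n$-manifold has degree divisible by $3$.*
3. *Every class in $H_n(X;\mathbb Z/2)$ is represented by a closed connected hyperbolic manifold.*

**Corollary E.** *An oriented cobordism class contains a closed connected hyperbolic manifold if and only if its Pontryagin numbers vanish. Every unoriented cobordism class of even Euler characteristic contains one.*

Thus non-bounding closed hyperbolic manifolds exist for every $n\ge4$, and orientable ones exist, for instance, for $n=5$. I do not know whether Theorem A holds for non-orientable manifolds of odd Euler characteristic.

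### Method

We do not glue hyperbolic pieces and then smooth the metric. Instead we immerse the punctured target in $\mathbb R^n$, turn the immersion into a partial covering of a fixed manifold $R$, and complete it to a finite covering (§4). Separability then gives a degree one map from a finite cover of $M$ to $R$ (§5). This proves Theorem B and Corollary C (§6). For Theorem A we use the same construction equivariantly (§§7–9).

The use of reflection manifolds like $R$ as universal domains is due to Gaifullin [Ga]. Section 4 is modelled on the Charney–Davis pieces, and on the completions of partial coverings due to Scott and to Haglund–Wise [HW1]. Sections 7 and 8 adapt transfer arguments of Becker–Gottlieb [BG] and Kahn–Priddy [KP].

## 2. Results used

Besides classical algebraic and differential topology, we use the following. In (T1) and (T3), $\Gamma$ is a cubulated hyperbolic group.

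**(T1)** A finite-index subgroup of $\Gamma$ acts freely on the cube complex with special quotient [Ag]. Quasiconvex subgroups of $\Gamma$ are closed in the profinite topology [HW1], and so are double cosets of quasiconvex subgroups [Mi].

**(T2)** Let $A_1,\dots,A_m$ be connected locally convex subcomplexes of a finite virtually special cube complex, all containing the base vertex. There is a finite based cover in which the components of the preimages of the $A_i$ containing the base vertex have connected intersection ([HW2, Theorem 4.25], [Sh, Theorem 1.8]).

**(T3)** $\Gamma$ is good in the sense of Serre [Sc, MZ]. Thus, for $q>0$ and $A$ finite, every class in $H^q(\Gamma;A)$ vanishes on a finite-index subgroup.

**(T4)** Uniform arithmetic lattices of simplest type in $\operatorname{Isom}(\mathbb H^n)$, with or without torsion, are cubulated [BW].

**(T5)** Let $G$ be finite, $W$ an orthogonal representation, and $Z$ a well-based $G$-space. Let $D_WZ$ be the space of finite families of disjoint little discs in $W$ labelled by points of $Z$, where discs labelled by the base point are discarded. Consider the collapse map $D_WZ\to\Omega^W\Sigma^WZ$.

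* If all fixed sets $Z^H$, $H\le G$, are connected, it is a weak equivalence on all fixed sets.
* If $W$ contains a trivial summand $\mathbb R^2$, it is a group completion on all fixed sets. That is, it induces the Grothendieck construction on $\pi_0$, and localization at $\pi_0$ on homology with field coefficients.

This is the equivariant approximation theorem; see [RS] and [GM, §1.2]. It is not needed for Theorem B or Corollary C.

## 3. The realization theorem and the model manifold

Fix a finite group $G\subset O(n)$, and write $V$ for $\mathbb R^n$ with this action. A *$G$-cover* of a $G$-space is a covering space together with a lift of the action.

Call $(M,G)$ *admissible* in either of the following cases.

* **(a)** $G=1$, and $M=\widetilde M/\Gamma$ is as in Theorem B.
* **(b)** $M=\mathbb H^n/\Gamma$ is a closed oriented manifold, where $\mathbb H^n$ is the unit ball in $V$. The group $G$ normalizes $\Gamma$, and $\Gamma\rtimes G$ is arithmetic of simplest type.

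Let $B$ be a path-connected $G$-space with a fixed base point $*$. An *immersed cycle* in $B$ is a triple $(E,\iota,\ell)$, where $E$ is a compact smooth $n$-dimensional $G$-manifold, $\iota:E\to V$ is an equivariant immersion, and $\ell:E\to B$ is a $G$-map equal to $*$ near $\partial E$. We orient $E$ by $\iota$. The *class* of the cycle is
$$\ell_*[E,\partial E]\in H_n(B,*)=H_n(B).$$

**Theorem 3.1.** *Let $(M,G)$ be admissible, and let $y\in H_n(B)$ be the class of an immersed cycle. There are a finite connected $G$-cover $M'\to M$ and a $G$-map $f:M'\to B$ with $f_*[M']=y$. If $\pi_1B$ is finitely generated, $f$ can be chosen $\pi_1$-surjective.*

We first construct the manifold through which the proof passes.

A finite $G$-invariant arrangement of linear hyperplanes with intersection $\{0\}$ divides $V$ into relatively open cones, called its faces. Choose equivariantly a unit vector in each nonzero face. The vectors belonging to chains of faces span a $G$-invariant complete simplicial fan, the *barycentric fan*.

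Let $\Sigma$ be the barycentric fan of the $G$-translates of the coordinate hyperplanes. Let $\mathcal A$ be the arrangement of hyperplanes spanned by the $(n-1)$-dimensional cones of $\Sigma$. Let $S$ be the set of unit vectors chosen for the barycentric fan of $\mathcal A$. Write $s<s'$ if the face containing $s$ lies in the boundary of the face containing $s'$. Distinct elements of one $G$-orbit in $S$ are incomparable. Put
$$R=\{t\in[0,1]^S:\ \{s:0<t_s<1\}\text{ is a chain}\},\qquad \theta(t)=\sum_{s\in S} t_s\,s .$$

The space $R$ is a connected cube complex with a $G$-action. We identify its vertices with the subsets $x\subset S$. The map $\theta$ is a homeomorphism from the open star of the vertex $0$ onto a neighbourhood of $0\in V$. Reflecting coordinates gives a chart at each vertex $x$, which we orient with the sign $(-1)^{|x|}$. So $R$ is a closed oriented $n$-manifold, a real moment-angle manifold.

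## 4. From immersions to finite covers of $R$

**Proposition 4.1.** *Theorem 3.1 holds with $R$ in place of $M$.*

### 4.1. A tiling

Tile each maximal cone of $\Sigma$, with unit generators $e_1,\dots,e_n$, by the parallelepipeds $\sum_i[a_i,a_i+1]e_i$, where $a_i\in\mathbb Z_{\ge0}$. This gives a $G$-invariant face-to-face tiling $\mathcal T$ of $V$.

For a cell $c$ of $\mathcal T$ and $w\in V$, let $c\cdot w$ be the cell whose relative interior contains $p+\varepsilon w$, where $p$ is in the relative interior of $c$ and $\varepsilon>0$ is small. It has $c$ as a face. The condition $c\cdot w=d$ is a condition on the signs of the coordinates of $w$ in one of the bases $(e_i)$. Hence $c\cdot w$ depends only on the face of $\mathcal A$ containing $w$.

For small $\delta>0$ we have $(c\cdot w)\cdot w'=c\cdot(w+\delta w')$. If $s<s'$, every positive combination of $s$ and $s'$ lies in the face of $s'$. Therefore
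$$(c\cdot s)\cdot s'=(c\cdot s')\cdot s=c\cdot s'\qquad(s<s').\tag{1}$$

Say that $x\subset S$ *fills* $c$ if all vectors of $x$ are parallel to $c$, and every edge vector of $c$ occurs with nonzero coefficient in some element of $x$. The empty set fills exactly the vertices of $\mathcal T$, and no other set fills a vertex. For $s\notin x$ write $x+s=x\cup\{s\}$.

**Lemma 4.2.** *Let $s\notin x$. If $x$ fills $c$, then $x+s$ fills $c\cdot s$. If $x+s$ fills $d$, there is exactly one face $c$ of $d$ such that $x$ fills $c$ and $c\cdot s=d$.*

*Proof.* The vector $s$ is parallel to $c\cdot s$, and it has a nonzero coefficient along each edge of $c\cdot s$ not parallel to $c$. This gives the first claim.

For the second, the edge directions of $c$ must be exactly those edge directions of $d$ that occur in $x$. In each remaining direction $s$ has a nonzero coefficient, and $c$ must lie on the side of $d$ from which $s$ points inward. These conditions define a unique face, which has the required properties. ∎

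### 4.2. Preparing the cycle

Let $(E,\iota,\ell)$ have class $y$. We may assume that $E$ is nonempty and connected and, if $\pi_1B$ is finitely generated, that $\ell$ is $\pi_1$-surjective.

To arrange this, first add free $G$-orbits of round annuli $S^{n-1}\times[0,1]$. Map them to $B$ through $[0,1]$ by based loops, chosen to generate $\pi_1B$ in the finitely generated case.

Points with trivial stabilizer are dense in $\partial E$, because an element acting as a reflection cannot fix an open piece of the boundary. So for each pair of boundary components we can attach a free orbit of $1$-handles, one of which joins that pair. Extend $\iota$ by thickening immersed arcs in $V$, and set $\ell=*$ on the handles. The old boundary and the handles form a connected set which maps to $*$ and meets every component. This gives the required properties. The class is unchanged since $n\geq2$.

Let $E_0\subset\operatorname{int}E$ be the complement of a thin invariant open collar, on whose closure $\ell=*$. There is $r>0$ such that, through every $p\in E_0$, the map $\iota|_{\operatorname{int}E}$ has a section over the $r$-ball about $\iota(p)$. Multiplying $\iota$ by a large constant, we may assume that all tiles have diameter less than $r$, and that $\operatorname{int}E_0$ contains a point $p_0$ lying over a vertex of $\mathcal T$.

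Let $L$ be the union of all lifts of closed tiles that meet $E_0$. By compactness there are finitely many. By uniqueness of lifts, two of them are disjoint or meet in a lifted common face. Thus $L$ is a finite $G$-invariant complex of parallelepipeds, and $E_0\subset\operatorname{int}L$.

For a cell $c$ of $L$, say that $x$ fills $c$ if it fills $\iota(c)$. Write $c\cdot s$ for the cell of $L$ that contains $c$ and lies over $\iota(c)\cdot s$, if there is one. It is then unique. It exists for every $s$ if the relative interior of $c$ meets $\operatorname{int}L$, in which case we call $c$ *interior*.

### 4.3. The cover

Consider the finite set
$$\mathcal F=\{(c,x):\ c\text{ is a cell of }L,\ x\subset S\text{ fills }c\}.$$
Whenever $s\notin x$ and $c\cdot s$ exists, join $(c,x)$ to $(c\cdot s,x+s)$ by an *$s$-edge*. By Lemma 4.2, each $(c,x)$ lies on at most one $s$-edge. It lies on exactly one if $s\in x$ or if $c$ is interior.

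**Lemma 4.3.** *If $s<s'$ and $\omega\in\mathcal F$ lies on an $s'$-edge, then $\omega$ lies on a $4$-cycle with edge labels $s,s',s,s'$.*

*Proof.* Let $x$ be the second entry of $\omega$. Delete those of $s,s'$ that belong to $x$, by moving along the corresponding edges, to reach $(c,x_0)$.

Consider the cell of $\omega$ if $s'\in x$, and otherwise the cell at the other end of its $s'$-edge. By (1), this cell of $L$ contains $c$ and lies over $\iota(c)\cdot s'$. So $c\cdot s'$ exists, and so does its face $c\cdot s$. By (1) again,
$$(c,x_0),\quad(c\cdot s,\,x_0+s),\quad(c\cdot s',\,x_0+s+s'),\quad(c\cdot s',\,x_0+s')$$
is a cycle of the required kind. It contains $\omega$ by uniqueness of edges. ∎

Let $r_s$ be the involution of $\mathcal F$ which exchanges the ends of each $s$-edge and fixes all other elements.

For $s<s'$, the involutions $r_s$ and $r_{s'}$ commute. On elements having an $s'$-edge this is Lemma 4.3. The lemma also shows that the set of remaining elements is $r_s$-invariant, and $r_{s'}$ fixes that set pointwise.

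We therefore get a finite $G$-cover $R^\sharp\to R$ with vertex set $\mathcal F\times2^S$. An edge in direction $s$ joins $(\omega,x)$ to $(r_s\omega,\,x\triangle\{s\})$. The commutation relations say exactly that the squares of $R$ lift.

Call a vertex of $R^\sharp$ *diagonal* if it has the form $((c,x),x)$. The neighbour of such a vertex in direction $s$ is diagonal exactly when $(c,x)$ lies on an $s$-edge. Let $\widehat L$ be the union of the cubes all of whose vertices are diagonal.

A cube of $\widehat L$ has a chain $\rho\subset S$ of directions and a bottom vertex $(c,x_0)$ with $x_0\cap\rho=\emptyset$. By (1), its other vertices are
$$(c\cdot\max\rho',\ x_0\cup\rho'),\qquad\emptyset\ne\rho'\subset\rho .$$
All these cells are faces of the cell $d$ of the top vertex.

Define a $G$-map $\varphi:\widehat L\to L$ by sending $(c,x)$ to the barycentre of $c$ and extending multi-affinely over each cube. The open cube just described maps into the relative interior of $d$.

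**Lemma 4.4.** *The set $\varphi^{-1}(\operatorname{int}L)$ is open in $R^\sharp$. The point $p_0$ has exactly one preimage under $\varphi$, and the local degree there is $+1$.*

*Proof.* Suppose a point of an open cube maps into $\operatorname{int}L$. Then the cell of the top vertex $\omega$ of that cube is interior, so $\omega$ has edges with all labels.

Take any cube of $R^\sharp$ of positive dimension at this vertex, with direction chain $\rho$, and let $s'=\max\rho$. By Lemma 4.3, the property of having an $s'$-edge is preserved by every $r_s$ with $s\in\rho$, and it implies having an $s$-edge. So all vertices of this cube are diagonal. Thus $\widehat L$ contains the star of $\omega$, which is a neighbourhood of the given point. The first claim follows by continuity of $\varphi$.

Only $\emptyset$ fills the vertex $p_0$, so $\varphi^{-1}(p_0)$ is the single vertex $(p_0,\emptyset)$. Use the coordinates $t$ on its open star. Let $t\neq0$, and let $s$ be the largest element of its support. Both $\theta(t)$ and $\iota\varphi(t)-\iota(p_0)$ lie in
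$$\{w:\ \iota(p_0)\cdot w=\iota(p_0)\cdot s\}.$$
This set is convex and does not contain $0$. The straight-line homotopy shows that $\varphi$ has the same local degree as the positive chart $\theta$. ∎

*Proof of Proposition 4.1.* Define $F:R^\sharp\to B$ to be $\ell\varphi$ on $\widehat L$, and $*$ outside $\varphi^{-1}(\operatorname{int}L)$. These two sets are closed and cover $R^\sharp$, and the definitions agree on their intersection. So $F$ is a continuous $G$-map.

Let $O$ be the component of $\operatorname{int}L$ containing $E_0$. The map $\varphi^{-1}(O)\to O$ is a proper map of oriented $n$-manifolds. By Lemma 4.4, it has degree one on one component $\widehat O$, and degree zero on all others. In particular $\widehat O$ is $G$-invariant.

Let $R'$ be the component of $R^\sharp$ containing $\widehat O$. It is a finite connected $G$-cover of $R$. By excision, $F_*$ factors as
$$H_n(R')\to H_n\big(R',R'\setminus\varphi^{-1}E_0\big)\xrightarrow{\ \varphi_*\ }H_n(O,O\setminus E_0)\xrightarrow{\ \ell_*\ }H_n(B,*).$$
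Hence $F_*[R']=y$.

Finally, the proper degree one map $\widehat O\to O$ is $\pi_1$-surjective. So $F|_{R'}$ is $\pi_1$-surjective if $\ell$ is. ∎

## 5. A degree one map to $R$

**Proposition 5.1.** *If $(M,G)$ is admissible, there are a finite connected $G$-cover $M_1\to M$ and a $G$-map $M_1\to R$ of degree one.*

*Proof.* The group $\Lambda=\Gamma\rtimes G$ acts properly and cocompactly on a CAT(0) cube complex $C$, which is Gromov hyperbolic. In case (b) this is (T4). After subdividing, $G$ fixes a vertex $o$.

There is a $\Lambda$-map $j:\widetilde M\to C$. In case (a), lift a homotopy equivalence $M\to C/\Gamma$. In case (b), use that finite subgroups have nonempty convex fixed sets in $C$. The map $j$ is a proper homotopy equivalence. Let $\overline C=C\cup\partial C$, a compact metrizable contractible space.

**Step 1.** *There is a $G$-map $b:\overline C\to V$, nonzero on $\partial C$, such that $bj$ has degree one over $0$.* This degree makes sense because $(bj)^{-1}(0)$ is compact.

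In case (b), $j$ is a quasi-isometry, and it extends to a homeomorphism from the unit sphere of $V$ to $\partial C$. Extend the inverse of this homeomorphism to a map $\overline C\to V$ by Tietze's theorem, and average over $G$. Then $bj$ extends to the closed ball by the identity on the sphere, so it has degree one.

In case (a), we have
$$\check H^{n-1}(\partial C)\cong H^n_c(C)\cong H^n_c(\widetilde M)=\mathbb Z,$$
and $\dim\partial C=n-1$ by [BM]. By Hopf's classification theorem, the positive generator is induced by a map $\partial C\to S^{n-1}$. Any extension $b:\overline C\to V$ works, by naturality of the connecting homomorphism.

**Step 2. Labelling distant hyperplanes.** For $s\in S$, let $O_s\subset V\setminus0$ be the open star of the ray through $s$ in the barycentric fan of $\mathcal A$. These open sets cover $V\setminus0$, and two of them meet only if their indices are comparable.

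*There is $r>0$ such that every convex subcomplex of $C$ missing the ball $B(o,r)$ is mapped by $b$ into some $O_s$.*

Otherwise, take counterexamples $Y_k$ with $d(o,Y_k)\to\infty$. After passing to a subsequence, there are points $y_k\in Y_k$ converging to some $\zeta\in\partial C$. By convexity, the Gromov products at $o$ of pairs of points of $Y_k$ tend uniformly to infinity. So $Y_k$ eventually lies in any given neighbourhood of $\zeta$. This is a contradiction, since $b(\zeta)$ lies in some $O_s$.

Choose a finite convex $G$-invariant subcomplex $P$ containing $b^{-1}(0)$ and all cubes that meet $B(o,r)$. This is possible because convex hulls of finite subcomplexes are finite. Let $U$ be the union of the open cubes having a vertex in $P$. It is an open neighbourhood of $P$ with compact closure.

Let $\mathcal H$ be the finite set of hyperplanes dual to edges with exactly one endpoint in $P$. By convexity, no $h\in\mathcal H$ crosses $P$. So its carrier $N(h)$, the convex subcomplex formed by the cubes that $h$ crosses, misses $B(o,r)$. Choose a label $\lambda(h)\in S$ with
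$$b(N(h))\subset O_{\lambda(h)}.\tag{2}$$
We can choose $\lambda$ equivariant. Indeed, if $g\in G$ fixes $h$, then $\lambda(h)$ and $g\lambda(h)$ are comparable by (2), hence equal.

**Step 3. Separation.** There is a finite-index subgroup $\Gamma_1\le\Gamma$, normal in $\Lambda$, such that for all $\gamma\in\Gamma_1$ and $h,h'\in\mathcal H$:

* (i) if $\gamma\overline U$ meets $\overline U$, then $\gamma=1$;
* (ii) if $\gamma N(h)$ meets $\overline U$, then $\gamma h=h$;
* (iii) if $\gamma N(h)$ meets $N(h')$, then $N(h)$ meets $N(h')$.

To see this, note that each stabilizer $\Gamma_h$ acts cocompactly on $N(h)$ and is quasiconvex. The elements of $\Gamma$ violating these conditions form a finite union of points, cosets $\gamma\Gamma_h$, and double cosets $\Gamma_{h'}\gamma\Gamma_h$. This union omits $1$, and it is profinitely closed by (T1).

Give an edge of $C$ the *colour* $s$ if it is dual to $\gamma h$ for some $\gamma\in\Gamma_1$ and some $h\in\mathcal H$ with $\lambda(h)=s$. By (iii) and (2), the colours occurring in any one cube form a chain.

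Let $C_s$ be the subcomplex of cubes having no edge of colour $s$. Its vertex links are full subcomplexes of those of $C$, so it is locally convex. Let $A_s$ be its component containing $o$.

By (ii), no edge of $P$ is coloured, whereas every edge leaving $P$ is coloured. So $P\subset A_s$ for all $s$, and $P$ is a component of $\bigcap_sC_s$. Apply (T2) to the images of the $A_s$ in $C/\Gamma_1$. We obtain a finite-index subgroup $\Gamma_2\le\Gamma_1$ with
$$\bigcap_s\Gamma_2A_s=\Gamma_2P.$$

Since $G$ permutes the $A_s$ and preserves $P$, each conjugate $g\Gamma_2g^{-1}$, $g\in G$, has the same property. Put $\Gamma'=\bigcap_{g\in G}g\Gamma_2g^{-1}$. The $\Gamma_1$-translates of $P$ are pairwise disjoint, so $\bigcap_g(g\Gamma_2g^{-1})P=\Gamma'P$. Hence
$$\bigcap_s\Gamma'A_s=\Gamma'P.\tag{3}$$

**Step 4. The map.** On the vertices of $C$, let $t_s=0$ on $\Gamma'A_s$ and $t_s=1$ elsewhere. Extend $t_s$ multi-affinely over the cubes.

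The set $\Gamma'A_s$ is a union of components of $C_s$. So on a cube with no edge of colour $s$, the function $t_s$ is constantly $0$ or constantly $1$. As the colours in a cube form a chain, $t=(t_s)$ maps $C$ into $R$. It is $\Gamma'$-invariant and $G$-equivariant. Hence $tj$ induces a $G$-map
$$M_1=\widetilde M/\Gamma'\to R.$$

We compute its degree over the vertex $0$. By (3), (i) and the convexity of $P$, we have $t^{-1}(0)=\Gamma'P$. Also $t$ maps $U$ into the open star of $0$, and $j^{-1}(U)$ embeds in $M_1$. So the degree equals the degree of $\theta tj:j^{-1}(U)\to V$ over $0$.

Let $z\in U\setminus P$, and suppose $t_s(z)>0$. The open cube containing $z$ has a vertex in $P$, where $t_s=0$. So this cube has an edge of colour $s$. By (ii), it lies in $N(h)$ for some $h\in\mathcal H$ with $\lambda(h)=s$. By (2), $b(z)\in O_s$.

Thus $\theta t(z)$ is a nonzero nonnegative combination of the generators of the smallest cone of the barycentric fan containing $b(z)$. The straight-line homotopy from $\theta t$ to $b$ therefore has no zeros in $U\setminus P$. Since $j^{-1}(P)$ is compact and contains $(bj)^{-1}(0)$, the degree equals that of $bj$ over $0$, which is one. ∎

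*Proof of Theorem 3.1.* Take $F:R'\to B$ from Proposition 4.1 and $M_1\to R$ from Proposition 5.1. Put $M'=M_1\times_RR'$. Degree one maps are $\pi_1$-surjective, so $M'$ is connected. The projection $M'\to R'$ is a $G$-map of degree one. Compose it with $F$. ∎

## 6. Proofs of Theorem B and Corollary C

Represent $\alpha$ by a map $\ell:N\to X$, with $N$ closed and stably parallelizable. By framed connected sum we may take $N$ connected. Homotope $\ell$ to be constant near a disc $D$.

The manifold $E=N\setminus\operatorname{int}D$ has the homotopy type of a complex of dimension less than $n$, so it is parallelizable. By the Hirsch–Poénaru theorem [Hi], it has an orientation-preserving immersion $\iota$ in $\mathbb R^n$. Then $(E,\iota,\ell)$ is an immersed cycle of class $\alpha$ for $G=1$. Theorem 3.1 gives the first assertion of Theorem B.

For the converse, recall that the classifying space for stable spherical fibrations has finite homotopy groups. By (T3), the finitely many successive obstructions to trivializing the Spivak fibration of $M$ can be killed by passing to finite covers. For every further finite cover $M'$, the Thom collapse is a degree one map $S^{n+k}\to\Sigma^kM'_+$. So $[M']$ and all its images are stably spherical. This proves Theorem B.

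For Corollary C, consider the Atiyah–Hirzebruch spectral sequence for the framed bordism of $X$. For $2\le r\le n$, the $r$-th differential leaving $H_n(X;\mathbb Z)$ takes values in a subquotient of $H_{n-r}(X;\pi^s_{r-1})$. Hence $d_n\alpha$ is stably spherical for every $\alpha\in H_n(X;\mathbb Z)$. Apply Theorem B to $d_n$ times the fundamental class. ∎

## 7. Reduction to finite holonomy

Put $k=\lfloor n/2\rfloor$. The normalizer in $O(n)$ of the standard maximal torus is
$$J=(O(2)\wr \mathfrak S_k)\times O(1)^{n-2k}.$$
Let $G_m\subset J$ be obtained by replacing $O(2)$ with the dihedral group generated by the rotation through $2\pi/m$ and a coordinate reflection.

**Proposition 7.1.** *Let $N$ be a closed connected smooth $n$-manifold with even Euler characteristic and vanishing rational Pontryagin classes. There are*

* *a closed connected manifold $N'$ and a stably tangential map $N'\to N$ of degree one,*
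* *a subgroup $G$ of some $G_m$, and a connected principal $G$-bundle $Y\to N'$,*

*such that $TN'$ is stably isomorphic to $Y\times_GV$.*

*Proof.* Let $w$ be the orientation character of $N$. Choose a rank $n$ bundle $\xi$ stably isomorphic to $TN$, as follows. For $n$ odd, take $\xi=TN$. For $n$ even, alter $TN$ over a disc by $-\chi(N)/2$ times $[TS^n]\in\pi_nBO(n)$, so that its twisted Euler number becomes zero.

The frame bundle $\mathrm{Fr}$ of $\xi$ is a principal $SO(n)$-bundle over the orientation double cover of $N$. All its rational characteristic classes vanish. The ring $H^*(SO(n);\mathbb Q)$ is generated by classes transgressing to Pontryagin and Euler classes [Bo], so the rational Serre spectral sequence degenerates. Therefore
$$H_n(\mathrm{Fr};\mathbb Q)\to H_n(N;\mathbb Q^w)\quad\text{is onto.}\tag{4}$$

Give $G_\infty=\bigcup_m G_m$ the discrete topology. For $K=J$, $G_\infty$ or $G_m$, put $Z_K=\mathrm{Fr}\times_KEK$. Let $\mathbf M_K$ be the Thom spectrum of the pullback of $-\xi$ to $Z_K$. Then $\pi_0\mathbf M_K$ is the bordism group of closed $n$-manifolds with a map to $Z_K$ and a stable isomorphism of the tangent bundle with the pullback of $\xi$. Each element has a degree over $N$.

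*There is an element of degree one in $\pi_0\mathbf M_J$.* The fibre $O(n)/J$ of $Z_J\simeq\mathrm{Fr}/J\to N$ is rationally acyclic [Bo], so its Euler characteristic is $1$. Take the zero set of a generic section of the vertical tangent bundle. Its normal bundle is the vertical tangent bundle, so its projection to $N$ is stably tangential. By the Poincaré–Hopf theorem in a generic fibre, the degree is $1$.

*This element lifts to $\pi_0\mathbf M_{G_\infty}$.* The homotopy fibre of $Z_{G_\infty}\to Z_J$ is that of $B(\mathbb Q/\mathbb Z)^k\to B(S^1)^k$. It is $K(\mathbb Q^k,1)$, which is $\mathbb F_p$-acyclic for every prime $p$.

By the Thom isomorphism, the cofibre $\mathbf C$ of $\mathbf M_{G_\infty}\to\mathbf M_J$ has zero mod $p$ homology for every $p$. It is bounded below, so it is a rational spectrum, and
$$\pi_0\mathbf C=H_n(Z_J,Z_{G_\infty};\mathbb Q^w).$$
The map $\pi_0\mathbf M_J\to\pi_0\mathbf C$ factors through $H_n(Z_J;\mathbb Q^w)=H_n(N;\mathbb Q^w)$. By (4), all of this group comes from $\mathrm{Fr}$, hence from $Z_{G_\infty}$. So the map is zero, and our element lifts.

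By compactness, the lift is represented by a manifold $N'\to Z_{G_m}$ for some $m$. The space $Z_{G_m}$ is connected, because $G_m$ meets both components of $O(n)$. So we can make $N'$ connected by $0$-surgeries. The pullback of $\xi$ to $N'$ is associated with a principal $G_m$-bundle. Let $Y$ be a component of that bundle, and $G$ its stabilizer. ∎

## 8. From free actions to immersed cycles

A closed manifold does not immerse in $V$, and puncturing it loses control of the tangent bundle. The next proposition gets around this by a transfer.

**Proposition 8.1.** *Let $Y$ be a closed connected smooth $n$-manifold with a free $G$-action and an equivariant isomorphism $TY\oplus\mathbb R^q\cong Y\times(V\oplus\mathbb R^q)$. There are*

* *a connected $G$-manifold $B$, with a fixed base point and finitely generated fundamental group,*
* *a finite connected $G$-cover $\widetilde B\to B$ and a $G$-map $e:\widetilde B\to Y$,*
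* *an immersed cycle in $B$, of class $y$,*

*such that $e_*\operatorname{tr}(y)=[Y]$, where $\operatorname{tr}:H_n(B)\to H_n(\widetilde B)$ is the transfer.*

*Proof.* **Step 1. Pontryagin–Thom.** Embed $Y$ equivariantly in $V\oplus W_0$, where $W_0$ contains two copies of the regular representation. Put $W=W_0\oplus V\oplus\mathbb R^q$. The hypothesis on $TY$ shows that the normal bundle of $Y$ in $V\oplus W$ is equivariantly isomorphic to $Y\times W$. The collapse $S^{V\oplus W}\to Y_+\wedge S^W$ is adjoint to a based $G$-map
$$a:S^V\to Q_0,$$
where $Q_0$ is the base-point component of $Q=\Omega^W\Sigma^W(Y_+)$.

Evaluation $Q\wedge S^W\to Y_+\wedge S^W$ induces a homomorphism $\sigma:H_n(Q)\to H_n(Y)$, and
$$\sigma a_*[S^V]=[Y].\tag{5}$$

**Step 2. Configuration spaces.** Let $B_d$ be the manifold of unordered configurations of $d$ distinct points of $W$, each labelled by a point of $Y$. Then $\coprod_dB_d$ is $G$-homotopy equivalent to $D_W(Y_+)$. Let $\mu:\coprod_dB_d\to Q$ be the collapse map.

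For $d\ge1$, let $\widetilde B_d\to B_d$ be the connected $d$-sheeted cover obtained by marking one point. Let $e:\widetilde B_d\to Y$ give the label of the marked point. The adjoint of $\mu|_{B_d}$ factors as
$$(B_d)_+\wedge S^W\to(\widetilde B_d)_+\wedge S^W\to Y_+\wedge S^W.$$
The first arrow is the collapse that induces the transfer [KP]. Thus
$$\sigma\mu_*=e_*\operatorname{tr}\quad\text{on }H_n(B_d).\tag{6}$$
Translating $\mu$ by a constant element of $Q$ does not change $\sigma\mu_*$, because $n>0$.

Let $H\le G$. Since $H$ acts freely on $Y$, an $H$-fixed configuration consists of free $H$-orbits. The set $W^\circ$ of points of $W$ with trivial $H$-stabilizer is connected, since its complement is a union of subspaces of codimension at least two.

So $B_d^H$ is empty unless $|H|$ divides $d$. In that case it is the space of configurations of $d/|H|$ points in $W^\circ/H$, with labels in a bundle with fibre $Y$, and it is connected.

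By (T5), $\pi_0(Q^H)=\mathbb Z$. This group maps to $\pi_0Q=\mathbb Z$ by multiplication by $|H|$. Hence $(Q_0)^H$ is the base-point component of $Q^H$.

**Step 3. Group completion.** Choose a configuration $z\in B_{|G|}^G$. Let $B_\infty$ be the telescope of
$$B_0\xrightarrow{+z}B_{|G|}\xrightarrow{+z}B_{2|G|}\to\cdots,$$
where addition uses a trivial direction in $W$. The maps $\mu-i\mu(z)$ on $B_{i|G|}$ are compatible up to $G$-homotopy. They assemble to a based $G$-map $\mu_\infty:B_\infty\to Q_0$.

By (T5) and Step 2, $\mu_\infty$ is a homology isomorphism of connected spaces on each fixed set. So its suspension is a weak equivalence on each fixed set. By the equivariant Whitehead theorem, the suspension of $a$ lifts up to based $G$-homotopy to $B_\infty\wedge S^1$.

By compactness, the lift lands in a finite part of the telescope. We obtain $B=B_{i|G|}$ for some $i\geq1$, based at $iz$, and a based $G$-map
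$$u:S^V\wedge S^1\to B\wedge S^1.$$
Let $y\in H_n(B)$ be the desuspension of $u_*[S^V\wedge S^1]$. Then $(\mu_\infty)_*y=a_*[S^V]$. By (5) and (6), $e_*\operatorname{tr}(y)=[Y]$. The configuration space $B$ has finitely generated fundamental group.

**Step 4. The immersed cycle.** All fixed sets of $B$ are connected. By (T5) for the trivial representation $\mathbb R$, we may assume that $u$ is the collapse associated with a based $G$-map $S^V\to D_{\mathbb R}B$. Thus each $v\in V$ determines finitely many disjoint intervals, labelled by points of $B\setminus\{*\}$.

Let $E'\subset V\times\mathbb R$ be the set of pairs $(v,\tau)$ such that $\tau$ is the centre of one of the intervals determined by $v$. Let $\ell':E'\to B$ give the label.

An interval whose label is not $*$ persists, and varies continuously, under small changes of $v$. So $E'$ is locally the graph of a continuous function, and the projection $\iota:E'\to V$ is an equivariant local homeomorphism. Give $E'$ the smooth structure pulled back by $\iota$.

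Choose a $G$-map $\kappa:B\to B$ which sends a neighbourhood of $*$ to $*$ and is based $G$-homotopic to the identity. For closed $A\subset B$ missing $*$, we have
$$\ell'^{-1}(A)=u^{-1}(A\times\{\text{midpoint}\}),$$
which is compact. So $\ell=\kappa\ell'$ equals $*$ outside a compact set. Choose a compact invariant codimension-zero submanifold $E\subset E'$ containing that set in its interior.

The map $(\kappa\wedge1)u$ factors as
$$S^V\wedge S^1\to(E/\partial E)\wedge S^1\xrightarrow{\ \ell\wedge1\ }B\wedge S^1.$$
The first arrow is the collapse onto the union of the intervals parametrized by $\operatorname{int}E$, and it preserves fundamental classes. Hence $(E,\iota,\ell)$ has class $y$. ∎

## 9. Proof of Theorem A

Hyperbolic manifolds are conformally flat, so their rational Pontryagin classes vanish. A degree one map is injective on rational cohomology. This proves (2)$\Rightarrow$(1).

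For the converse we need an equivariant form of the Deligne–Sullivan theorem that closed hyperbolic manifolds are virtually stably parallelizable.

**Lemma 9.1.** *Let $G\subset G_m$. There is an admissible pair $(M,G)$ of type (b) with the following property. The bundles on $M\times_GEG$ induced by $TM$ and by $V$ become stably isomorphic after pullback to any complex of dimension at most $n$.*

*Proof.* The entries of $G$ lie in the totally real field
$$\mathbb K=\mathbb Q\big(\sqrt2,\ \cos\tfrac{2\pi}m,\ \sin\tfrac{2\pi}m\big)\neq\mathbb Q.$$
Choose $c\in\mathbb K$ positive, with all its other real embeddings negative. The group $G$ preserves the form $x_1^2+\dots+x_n^2-cx_0^2$. It also preserves the $\mathcal O_{\mathbb K}$-lattice $\sum_{g\in G}g\,\mathcal O_{\mathbb K}^{n+1}$.

The isometries of $\mathbb H^n$ preserving this lattice form a uniform arithmetic lattice of simplest type containing $G$. Let $\Gamma$ be a torsion-free, orientation-preserving, normal subgroup of finite index. Then $M=\mathbb H^n/\Gamma$ gives an admissible pair. We shall replace $\Gamma$ finitely many times by finite-index subgroups normalized by $G$. Such subgroups are cofinal among all finite-index subgroups.

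Put $Z=M\times_GEG$. The image of the origin in $M$ is a fixed point with tangent representation $V$. It gives a section $BG\subset Z$ over which our two bundles agree. So their difference defines a map
$$\delta:Z/BG\to BO.$$
Its rational Pontryagin classes vanish, since $\widetilde H^*(Z/BG;\mathbb Q)$ injects into $H^*(M;\mathbb Q)$.

Let $A$ be a finite abelian group. By (T3) and the Serre spectral sequence of $Z\to BG$, the direct limit of $H^*(Z;A)$ as $\Gamma$ shrinks is $H^*(BG;A)$. So every class in $\widetilde H^*(Z/BG;A)$ is killed by shrinking $\Gamma$. The same holds for every torsion integral class, since it is the Bockstein of a class with finite coefficients.

Now lift $\delta$ successively through the Whitehead tower of $BO$. The obstruction at stage $i$ lies in $\widetilde H^i(Z/BG;\pi_iBO)$. If $4\nmid i$, the coefficient group is finite. If $4\mid i$, a nonzero multiple of the obstruction equals $p_{i/4}(\delta)$, so the obstruction is torsion. In either case we can kill it by shrinking $\Gamma$.

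After $n$ stages, $\delta$ lifts to the $n$-connected cover of $BO$. This proves the lemma. ∎

*Proof of (1)$\Rightarrow$(2).* If $N$ is orientable, then $\chi(N)$ is even. This is automatic when $4\nmid n$. When $4\mid n$, it holds because the signature vanishes.

So in all cases Proposition 7.1 gives $N'\to N$, a finite group $G$, and a $G$-bundle $Y\to N'$. The $G$-manifold $Y$ satisfies the hypothesis of Proposition 8.1, which gives $B$, $\widetilde B$, $e$ and $y$.

Take $M$ from Lemma 9.1. By Theorem 3.1, there are a finite connected $G$-cover $M'\to M$ and a $\pi_1$-surjective $G$-map $f:M'\to B$ with $f_*[M']=y$. Put
$$M''=M'\times_B\widetilde B.$$
This is a finite connected $G$-cover of $M$. So it is a closed hyperbolic manifold on which $G$ acts by isometries.

By naturality of the transfer, the $G$-map $M''\to\widetilde B\to Y$ sends $[M'']$ to $e_*\operatorname{tr}(y)=[Y]$. Since $G$ acts freely on $Y$, it acts freely on $M''$. Hence $M''/G$ is a closed connected hyperbolic manifold. We get a map
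$$\psi:M''/G\to Y/G=N',$$
which pulls back the $G$-bundle $Y$ to $M''$.

Apply Lemma 9.1 to the map $M''/G\simeq M''\times_GEG\to M\times_GEG$. It gives stable isomorphisms
$$T(M''/G)\cong M''\times_GV=\psi^*(Y\times_GV)\cong\psi^*TN'.$$
So $\psi$ is stably tangential. Its degree equals that of $M''\to Y$, which is one. Compose $\psi$ with $N'\to N$. ∎

## 10. Proofs of Corollaries D and E

**Lemma 10.1.** *Let $X$ be a connected CW complex. The following bordism classes over $X$ have connected representatives with vanishing rational Pontryagin classes:*

* *every unoriented class;*
* *every oriented class $[f:N\to X]$ such that $f_*(p_I(N)\cap[N])=0$ in $H_*(X;\mathbb Q)$ for all Pontryagin monomials $p_I$ of positive degree.*

*Proof.* Let $\mathcal B$ be the homotopy fibre of $(p_i):BSO\to\prod_iK(\mathbb Q,4i)$. Manifolds with a $\mathcal B$-structure have vanishing rational Pontryagin classes.

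The fibre of $\mathcal B\to BSO$ is $\mathbb F_p$-acyclic for all $p$. As in §7, the cofibre $\mathbf C$ of $M\mathcal B\to MSO$ is a rational spectrum. So the obstruction to lifting a bordism class to $M\mathcal B_n(X)$ lies in the rational vector space $\mathbf C_n(X)$.

The hypothesis says that a nonzero multiple of our class comes from framed bordism, and that multiple lifts. So the obstruction vanishes.

The same argument applies to $BO$. There the obstruction always vanishes, because unoriented bordism is $2$-torsion. In both cases $0$-surgeries make the representative connected. ∎

*Proof of Corollary E.* Hyperbolic manifolds have zero Pontryagin numbers. Conversely, given a class as in the statement, apply Lemma 10.1 with $X$ a point, and then Theorem A. A stably tangential degree one map preserves all Stiefel–Whitney and Pontryagin numbers. These determine the cobordism class [Th, Wa]. ∎

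*Proof of Corollary D.* Part (1) follows from Theorem A, after taking connected sums.

For (3), represent the class by a closed manifold [Th]. If its Euler characteristic is odd, add a copy of $\mathbb{RP}^n$ mapped to a point. The parity of the Euler characteristic is a bordism invariant, so Lemma 10.1 and Theorem A apply.

For (2), let $n\le5$. The class is represented by some $f:N\to X$ with $N$ smooth, connected and oriented [Th]. It suffices to arrange the hypothesis of Lemma 10.1 without changing the homology class.

* For $n\le3$ there is nothing to do.
* For $n=4$, add $-N$ mapped to a point.
* For $n=5$, apply the signature theorem to a hypersurface dual to $a\in H^1(N;\mathbb Z)$. It gives $\langle a\,p_1,[N]\rangle\in3\mathbb Z$ for every $a$. So $p_1\cap[N]=3[\gamma]$ rationally, for some loop $\gamma$ in $N$. Add $-(S^1\times\mathbb{CP}^2)$, mapped to $X$ through the loop $f\gamma$.

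For $n\geq 6$, let $N=\mathbb{CP}^3$ if $n=6$, and $N=\mathbb{CP}^3\times S^{n-6}$ otherwise. There is a class $a\in H^{n-4}(N;\mathbb Z)$ whose mod $3$ Steenrod power $\mathcal P^1a$ generates $H^n(N;\mathbb Z/3)$.

Let $f:M\to N$ be a map from a closed connected oriented hyperbolic $n$-manifold. By Wu's formula [MS, §19],
$$\mathcal P^1f^*a=\pm\,p_1(M)\,f^*a \pmod 3.$$
The integral class $p_1(M)f^*a$ is a torsion element of $H^n(M;\mathbb Z)=\mathbb Z$, so it is zero. Hence $3$ divides $\deg f$. ∎

## References

[Ag] I. Agol, The virtual Haken conjecture, with an appendix by I. Agol, D. Groves and J. Manning, *Doc. Math.* 18 (2013).

[BG] J. C. Becker, D. H. Gottlieb, The transfer map and fiber bundles, *Topology* 14 (1975).

[BM] M. Bestvina, G. Mess, The boundary of negatively curved groups, *J. Amer. Math. Soc.* 4 (1991).

[Bo] A. Borel, Sur la cohomologie des espaces fibrés principaux et des espaces homogènes de groupes de Lie compacts, *Ann. of Math.* 57 (1953).

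[Br] R. Brooks, On branched coverings of 3-manifolds which fiber over the circle, *J. Reine Angew. Math.* 362 (1985).

[BRR] M. Bustamante, E. Reyes, S. Riolo, Stably tangential strict hyperbolization, arXiv:2604.05956.

[BW] N. Bergeron, D. T. Wise, A boundary criterion for cubulation, *Amer. J. Math.* 134 (2012).

[CD] R. Charney, M. Davis, Strict hyperbolization, *Topology* 34 (1995).

[Ch] J. G. Chen, Non-cobordant hyperbolic manifolds, arXiv:2501.11610.

[CT] J. Carlson, D. Toledo, Harmonic mappings of Kähler manifolds to locally symmetric spaces, *Publ. Math. IHÉS* 69 (1989).

[Ga] A. A. Gaifullin, Universal realisators for homology classes, *Geom. Topol.* 17 (2013).

[GM] B. Guillou, J. P. May, Equivariant iterated loop space theory and permutative $G$-categories, *Algebr. Geom. Topol.* 17 (2017).

[Hi] M. W. Hirsch, On imbedding differentiable manifolds in Euclidean space, *Ann. of Math.* 73 (1961).

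[HW1] F. Haglund, D. T. Wise, Special cube complexes, *Geom. Funct. Anal.* 17 (2008).

[HW2] F. Haglund, D. T. Wise, A combination theorem for special cube complexes, *Ann. of Math.* 176 (2012).

[KL] D. Kotschick, C. Löh, Fundamental classes not representable by products, *J. London Math. Soc.* 79 (2009).

[KP] D. S. Kahn, S. B. Priddy, Applications of the transfer to stable homotopy theory, *Bull. Amer. Math. Soc.* 78 (1972).

[LR] J.-F. Lafont, L. Ruffoni, Special cubulation of strict hyperbolization, *Invent. Math.* 236 (2024).

[LS] Y. Liu, H. Sun, Virtual 1-domination of 3-manifolds, *Compos. Math.* 154 (2018).

[Mi] A. Minasyan, Separable subsets of GFERF negatively curved groups, *J. Algebra* 304 (2006).

[MS] J. Milnor, J. Stasheff, *Characteristic Classes*, Princeton University Press, 1974.

[MZ] A. Minasyan, P. Zalesskii, Virtually compact special hyperbolic groups are conjugacy separable, *Comment. Math. Helv.* 91 (2016).

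[O1] P. Ontaneda, Normal smoothings for Charney–Davis strict hyperbolizations, arXiv preprint, 2014.

[O2] P. Ontaneda, Riemannian hyperbolization, *Publ. Math. IHÉS* 131 (2020).

[RS] C. Rourke, B. Sanderson, Equivariant configuration spaces, *J. London Math. Soc.* 62 (2000).

[Sc] K. Schreve, The strong Atiyah conjecture for virtually cocompact special groups, *Math. Ann.* 359 (2014).

[Sh] S. Shepherd, Imitator homomorphisms for special cube complexes, *Trans. Amer. Math. Soc.* 376 (2023), arXiv:2107.10925.

[Su] H. Sun, Virtual domination of 3-manifolds, *Geom. Topol.* 19 (2015).

[Th] R. Thom, Quelques propriétés globales des variétés différentiables, *Comment. Math. Helv.* 28 (1954).

[Wa] C. T. C. Wall, Determination of the cobordism ring, *Ann. of Math.* 72 (1960).
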